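\documentclass[11pt,centertags]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4,hyperref}
\numberwithin{equation}{section}
\def\p{\partial}
\def\b{\bar}
\def\o{\overline}
\def\mb{\mathbb}
\def\ddb{\partial\bar\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[Quasi-positive orthogonal bisectional curvature]{Compact Hermitian manifolds with quasi-positive orthogonal bisectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using the Hermitian curvature flow, we prove that a compact Hermitian manifold of dimension $n\geq2$ is biholomorphic to $\mb{P}^n$ if its orthogonal Chern bisectional curvature is nonnegative everywhere and positive at one point. No K\"ahler assumption is made on the metric or on the manifold.
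\end{abstract}
\maketitle

\setcounter{section}{-1}

\section{Introduction}

By the theorems of Siu-Yau \cite{SY} and Mori \cite{Mori}, $\mb{P}^n$ is the only compact K\"ahler manifold with positive bisectional curvature. This result has been extended in two directions. The first keeps the K\"ahler condition and asks for positivity only on orthogonal pairs of vectors. Chen \cite{Chen} treated this case when $c_1>0$. Gu-Zhang \cite{GZ} removed that assumption and also classified the nonnegative case, and Feng-Liu-Wan \cite{FLW} gave a proof by energy minimizing spheres. The second direction drops the K\"ahler condition but keeps all pairs of vectors. Mori's theorem covers Hermitian metrics with positive Chern bisectional curvature, and Ustinovskiy \cite{U1} showed that it suffices to have nonnegativity everywhere and positivity at one point. He also proved that his flow preserves positive orthogonal bisectional curvature \cite{U2}. For the Riemannian curvature, Kalafat-Koca \cite{KK} characterized $\mb{P}^2$ by orthogonal bisectional curvature among conformally K\"ahler surfaces. It is natural to ask whether both extensions can be made at once, in all dimensions. We prove that they can (see Definition \ref{def} for the terminology).

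\begin{thm}\label{main}
Let $(M,h)$ be a compact connected Hermitian manifold of dimension $n\geq2$. Suppose that the orthogonal bisectional curvature of the Chern connection is nonnegative on $M$ and positive at one point. Then $M$ is biholomorphic to $\mb{P}^n$.
\end{thm}

To our knowledge this is new even when the curvature is positive everywhere and $M$ is projective. The Hopf manifold $(\mb{C}^n\setminus0)/(z\sim2z)$, with $h_{i\b j}=|z|^{-2}\delta_{ij}$, shows that the hypothesis is sharp in two ways. With $\nu=z^i\p_i$, its curvature is
$$R(X,\b X,Y,\b Y)=\big(|X|^2-|\langle X,\nu\rangle|^2\big)|Y|^2.$$
This is nonnegative, and for $Y\ne0$ it vanishes only when $X$ lies in one line. Moreover $R(X,\b X,Y,\b Y)+R(Y,\b Y,X,\b X)\geq1$ for orthonormal $X,Y$, so the other natural Hermitian version of the K\"ahler condition does not characterize $\mb{P}^n$. We do not classify the manifolds whose curvature is merely nonnegative. That problem is open even for the full bisectional curvature (cf. \cite{Li}).

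The main difficulty is to prove $c_1(M)>0$. In \cite{GZ,FLW} this follows from a Bochner formula and the positivity of the scalar curvature, both of which use the K\"ahler symmetries. Here it is not even clear at the outset that $M$ carries a nonzero closed positive $(1,1)$-current. We produce one by running Ustinovskiy's flow up to its maximal time. The key step is an estimate showing that the metric shrinks to zero in all directions, in the $L^1$ sense. A linear heat flow turns the resulting current into a K\"ahler form, and Mori's theorem finishes the proof.

The paper is arranged as follows. In Section 1 we write the flow as a scalar equation on $T^*M$ and establish the curvature conditions that hold along it. In Section 2 we prove the shrinking estimate. In Section 3 we show that $c_1(M)>0$ and deduce Theorem \ref{main}.

\section{The Hermitian Curvature Flow on the Cotangent Bundle}

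In this section we express the curvature and the flow through a function on the cotangent bundle, and then prove two positivity results.

Throughout, $M$ is a compact connected complex manifold of dimension $n\geq2$, and $TM$, $T^*M$ are its holomorphic tangent and cotangent bundles. We identify real $(1,1)$-forms with Hermitian forms, so $\ddb f$ stands for $(f_{i\b j})$. The summation convention is used. For a Hermitian metric $g$ put
$$R_{i\b jk\b l}=-\p_i\p_{\b j}g_{k\b l}+g^{p\b q}\p_ig_{k\b q}\p_{\b j}g_{p\b l},\qquad \Ric(g)=-\ddb\log\det g,\qquad \Delta_g=g^{i\b j}\p_i\p_{\b j}.$$

\begin{defn}\label{def}
The orthogonal bisectional curvature of $g$ is \emph{nonnegative} (resp. \emph{positive}) at $x$ if $R(X,\b X,Y,\b Y)\geq0$ (resp. $>0$) for all nonzero $X,Y\in T_xM$ with $\langle X,Y\rangle_g=0$.
\end{defn}

In canonical coordinates $(z^i,\xi_i)$ on $T^*M$, consider the globally defined objects
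$$u_g=g^{i\b j}\xi_i\b\xi_j,\qquad \lambda=\xi_i\,dz^i,\qquad \Pi=\p_{\xi_i}\wedge\p_{z^i}.$$
For a nonzero covector $\xi=\langle\cdot,Y\rangle_g$ set
$$\Theta_g(X,\xi)=R(X,\b X,Y,\b Y)/|Y|_g^2 .$$
Orthogonality of $X$ and $Y$ then reads $\xi(X)=0$. Let $W$ be a $(1,0)$-vector on $T^*M$ at $\xi$, with projection $X$ and with vertical part $W^v$ for the Chern connection. Computing in a holomorphic frame which is normal at the base point gives
\begin{equation}\label{hess}
\ddb u_g(W,\o W)=u_g(\xi)\,\Theta_g(X,\xi)+|W^v|_g^2 .
\end{equation}
So $u_g\Theta_g(X,\xi)$ is the minimum of the left side over all lifts $W$ of $X$. Let $h$ be another metric and $f\in C^\infty(M)$. Since $e^fu_h=u_{e^{-f}h}$ and $\Theta_{e^{-f}h}=\Theta_h+\ddb f$, we obtain a comparison principle: \emph{if $\log(u_g/u_h)-f$ has a local minimum at $\xi\neq0$, then}
\begin{equation}\label{comp}
\Theta_g(X,\xi)\geq\Theta_h(X,\xi)+\ddb f(X,\b X)\qquad\text{for all }X.
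\end{equation}

We call $g$ \emph{admissible} if the Hermitian form
$$\alpha_g=\ddb u_g+\lambda\otimes\b\lambda$$
is positive definite off the zero section. By \eqref{hess}, this means that
\begin{equation}\label{adm}
\Theta_g(X,\xi)+|\xi(X)|^2/u_g(\xi)>0\qquad\text{for all }X\neq0,\ \xi\neq0 .
\end{equation}
By compactness, if $g$ has positive orthogonal bisectional curvature, then $Cg$ is admissible for large constants $C$. Summing \eqref{adm} over a unitary coframe shows that an admissible metric satisfies
\begin{equation}\label{ric}
\Ric(g)\geq-g.
\end{equation}

Any Hermitian form $\beta$ induces a Hermitian form $|\cdot|^2_\beta$ on bivectors, with
$$|v\wedge v'|_\beta^2=\beta(v,\b v)\beta(v',\b v')-|\beta(v,\b v')|^2.$$
If $0\leq\beta\leq\beta'$, then $0\leq|\cdot|^2_\beta\leq|\cdot|^2_{\beta'}$. We study the equation
\begin{equation}\label{flow}
\p_tu_g=|\Pi|^2_{\alpha_g}=|\Pi|^2_{\ddb u_g}+u_g .
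\end{equation}
In coordinates it reads
\begin{equation}\label{flow2}
\p_tg^{k\b l}=g^{i\b j}\p_i\p_{\b j}g^{k\b l}-\p_ig^{k\b j}\,\p_{\b j}g^{i\b l}+g^{k\b l}.
\end{equation}
Up to the last term, which is a normalization, this is Ustinovskiy's flow \cite{U1}, a member of the Streets-Tian family \cite{ST}. It is a strictly parabolic system, so every initial metric has a smooth solution on a maximal interval $[0,T)$, $0<T\leq\infty$.

Suppose that $g$ is admissible. Let $e_a$ be a $g$-unitary basis of $T_xM$, let $\tilde e_a$ be its horizontal lift at $\xi\ne0$, and let $v_a$ be the vertical vectors given by the dual basis. The $v_a$ are $\alpha_g$-orthonormal and $\alpha_g$-orthogonal to all $\tilde e_b$. Also, $\Pi-\sum v_a\wedge\tilde e_a$ is a combination of the $v_a\wedge v_b$. Hence $|\Pi|^2_{\alpha_g}\geq\sum_a\alpha_g(\tilde e_a,\o{\tilde e_a})$, and each summand is positive. In particular
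\begin{equation}\label{speed}
|\Pi|^2_{\alpha_g}>0,\qquad |\Pi|^2_{\alpha_g}\geq u_g(\xi)\,\Theta_g(e,\xi)\quad\text{for every $g$-unit vector }e.
\end{equation}

The next two propositions belong to the theory of invariant curvature conditions of Wilking \cite{Wil} and Ustinovskiy \cite{U2}, who also proves a strong maximum principle. We give direct proofs of the precise forms that we need.

\begin{prop}\label{quasi}
If $h$ satisfies the hypothesis of Theorem \ref{main}, then the solution of \eqref{flow} with $g(0)=h$ has positive orthogonal bisectional curvature everywhere for $0<t<T$.
\end{prop}

\begin{proof}
Fix $t_0<T$ and write $u=u_{g(t)}$, $t\leq t_0$. Let $y^a$ denote the coordinates $(z,\xi)$, and write $\Pi=\frac12\Pi^{ac}\p_a\wedge\p_c$. On the holomorphic tangent bundle of $T^*M$ use the coordinates $(y,W)=(z,\xi,X,V)$, and set
$$q=u_{a\b b}W^a\o{W^b},\qquad r=|X|_h^2\,|\xi|_h^2,\qquad \ell=\xi_iX^i,$$
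$$\hat\Pi=\Pi^{ac}\p_{y^a}\wedge\p_{W^c}=\p_{\xi_i}\wedge\p_{X^i}+\p_{V_i}\wedge\p_{z^i}.$$
We have $|\Pi|^2_{\ddb u}=\frac12\Pi^{ac}\o{\Pi^{bd}}u_{a\b b}u_{c\b d}$. Differentiating \eqref{flow} along $W$ and $\o W$ gives
\begin{equation}\label{qflow}
\p_tq=\Pi^{ac}\o{\Pi^{bd}}\big(u_{a\b bW\o W}\,u_{c\b d}+u_{a\b bW}\,u_{c\b d\o W}\big)+q=|\hat\Pi|^2_{\ddb q}+q .
\end{equation}

Let $f$ be a smooth function on $M\times[0,t_0]$ with $|f|\leq1$, and put $F=q-fr$. Suppose that at some time $F\geq0$ on the smooth hypersurface $S=\{\ell=0,\ X\neq0,\ \xi\neq0\}$, and that $F(p)=0$ at a point $p\in S$ with $|X|_h=|\xi|_h=1$. We claim that at $p$
\begin{equation}\label{Fineq}
\p_tF\geq(\Delta_g-\p_t)f-C(|f|+|\p f|_g),
\end{equation}
where $C$ does not depend on $f$ or $p$.

The contraction of $\hat\Pi$ with $d\ell$ is $Z=X^i\p_{X^i}-\xi_i\p_{\xi_i}$. Both $q$ and $r$ are invariant under $(z,\xi,X,V)\mapsto(z,\xi/s,sX,V)$. Thus $ZF=0$, and $Z$ lies in the kernel of $\ddb F$. If $d\ell(N)=1$, then $\hat\Pi-N\wedge Z\in\Lambda^2T_pS$. Since $\ddb F\geq0$ on $T_pS$, we get $|\hat\Pi|^2_{\ddb F}\geq0$ at $p$.

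Next, $W$ is the horizontal lift of $X$ at $p$ by \eqref{hess}, so $p$ lies in a fixed compact set. In $|\hat\Pi|^2_\beta$, the entry $\beta_{z^i\b z^j}$ occurs only in the product $\beta_{V_i\b V_j}\beta_{z^i\b z^j}$, and $q_{V_i\b V_j}=g^{i\b j}$. As $fr$ does not depend on $V$, we also have $|\hat\Pi|^2_{\ddb(fr)}=f^2|\hat\Pi|^2_{\ddb r}$. Therefore
$$|\hat\Pi|^2_{\ddb q}=|\hat\Pi|^2_{\ddb F}+\Delta_gf+O(|f|+|\p f|_g)\quad\text{at }p.$$
Together with \eqref{qflow} and $q(p)=f$, this proves \eqref{Fineq}.

Choose a smooth function $v_0\not\equiv0$ with $0\leq v_0\leq1$ such that $\Theta_h(X,\xi)\geq v_0^2$ for all $h$-unit $X,\xi$ with $\xi(X)=0$. Solve $\p_tv=\Delta_{g(t)}v$ with $v(0)=v_0$. Then $0<v\leq1$ for $t>0$. Put $A=C^2+C+1$ and $f=e^{-At}v^2-\epsilon e^{At}$, where $0<\epsilon\leq e^{-At_0}$. Then
$$(\Delta_g-\p_t)f=e^{-At}\big(Av^2+2|\p v|_g^2\big)+A\epsilon e^{At}>C(|f|+|\p f|_g).$$
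We have $F>0$ on $S$ at $t=0$. If $F$ acquired a first zero on $S$, by homogeneity we could take it with $|X|_h=|\xi|_h=1$. There $\p_tF\leq0$, contrary to \eqref{Fineq}. So $F>0$ on $S$ for all $t\leq t_0$. Letting $\epsilon\to0$ gives $q\geq e^{-At}v^2r$ on $S$, and the result follows from \eqref{hess}.
\end{proof}

\begin{prop}\label{keep}
If $g(0)=h$ is admissible, then $g(t)$ is admissible for all $t\in[0,T)$.
\end{prop}

\begin{proof}
Write $\alpha=\alpha_{g(t)}$. Its determinant in canonical coordinates is globally defined, because changes of canonical coordinates have Jacobian $1$. Where $\alpha>0$, the operator $\mathcal L=\Pi^{ac}\o{\Pi^{bd}}\alpha_{c\b d}\,\p_a\p_{\b b}$ is elliptic, and we claim that
\begin{equation}\label{det}
(\p_t-\mathcal L)\log\det\alpha\geq0 .
\end{equation}
Fix a point and a time. After a constant linear change of the coordinates $(z,\xi)$, we may assume that $\alpha_{a\b b}=\delta_{ab}$ there. The coefficients $\Pi^{ac}$ and $\sigma_{ab}=\p_a\lambda_b-\p_b\lambda_a$ are constant, and $\Pi^{ac}\sigma_{ae}=\delta^c_e$.

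We need an algebraic fact. If a matrix $A$ satisfies $A_{ea}-A_{ae}=\kappa\sigma_{ea}$ for some $\kappa\in\mb C$, then
\begin{equation}\label{alg}
\sum_{c,e}|\Pi^{ac}A_{ae}|^2=\sum_{c,e}|\Pi^{ac}A_{ea}|^2 .
\end{equation}
Indeed, put $Q^c_e=\Pi^{ac}A_{ea}$. Then $\Pi^{ac}A_{ae}=Q_e^c+\kappa\delta_e^c$ and $\tr Q=\frac\kappa2\Pi^{ae}\sigma_{ea}=-n\kappa$. Since $Q$ has size $2n$, it follows that $|Q+\kappa I|^2=|Q|^2$.

Now set $P_e^{cb}=\Pi^{ac}\p_e\alpha_{a\b b}$. From $\p_t\alpha=\ddb|\Pi|^2_\alpha$ we get, at the chosen point,
\begin{align*}
\p_t\log\det\alpha&=\sum_{c,e}\Pi^{ac}\o{\Pi^{bc}}\,\p_e\p_{\b e}\alpha_{a\b b}-\sum_{b,c,e}P_e^{cb}\,\o{P_e^{bc}},\\
\mathcal L\log\det\alpha&=\sum_{c,e}\Pi^{ac}\o{\Pi^{bc}}\,\p_a\p_{\b b}\alpha_{e\b e}-\sum_{b,c,e}|\Pi^{ac}\p_a\alpha_{e\b b}|^2 .
\end{align*}
Recall that $\alpha_{a\b b}=u_{a\b b}+\lambda_a\b\lambda_b$. The function $u$ contributes equally to the first sums of the two lines. So does $\lambda$, by \eqref{alg} with $A_{ea}=\p_e\lambda_a$. For fixed $b$, \eqref{alg} also applies to $A_{ea}=\p_e\alpha_{a\b b}$, with $\kappa=\b\lambda_b$. Hence the last sum of the second line equals $\sum|P_e^{cb}|^2$, and
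$$(\p_t-\mathcal L)\log\det\alpha=\frac12\sum_{b,c,e}|P_e^{cb}-P_e^{bc}|^2 .$$
This proves \eqref{det}.

Suppose that $t_1<T$ is the first time at which $g(t)$ is not admissible. The function $\psi=\log\det\alpha-n\log u_h$ is invariant under scaling of $\xi$, so for $t<t_1$ it attains its spatial minimum on the compact set $\{u_h=1\}$. At a minimum point, \eqref{det} gives $\p_t\psi\geq n\mathcal L\log u_h$. The right side is bounded, since $g$ is smooth on $[0,t_1]$. Thus $\psi$ is bounded below on $[0,t_1)$, and $\alpha(t_1)$ is positive definite. This is a contradiction.
\end{proof}

\section{Shrinking of the Metric}

In this section we prove the main estimate. We assume that $h$ is admissible and let $g=g(t)$, $0\leq t<T$, solve \eqref{flow} with $g(0)=h$. By compactness there is $\delta>0$ with
\begin{equation}\label{delta}
\Theta_h(X,\xi)\geq\delta|X|_h^2\qquad\text{whenever }\xi(X)=0 .
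\end{equation}
By Proposition \ref{keep} and \eqref{speed}, $u_g$ increases in $t$, so $g\leq h$. At each point we can choose a $g$-unitary, $h$-orthogonal basis $e_1,\dots,e_n$, with dual basis $e^1,\dots,e^n$, such that the numbers $\mu_a=|e_a|_h^2$ satisfy
$$\mu_1\geq\dots\geq\mu_n\geq1 .$$
On the fibre, $u_g/u_h$ has maximum $\mu_1$ and minimum $\mu_n$. The basis can be chosen so that any given minimizer is a multiple of $e^n$. Put
$$m(t)=\max_M\mu_1,\qquad \tau=h_{k\b l}g^{k\b l}=\sum_a\mu_a,\qquad w(x,t)=1+\int_0^t\tau(x,s)\,ds .$$

\begin{lemma}\label{blow}
We have $\int_0^Tm(t)\,dt=\infty$.
\end{lemma}

\begin{proof}
Suppose that the integral is finite. Since $m\geq1$, we have $T<\infty$. At a maximum point of $u_g/u_h$ we have $\ddb u_g\leq m\,\ddb u_h$, hence $0<\alpha_g\leq m\alpha_h$ and $|\Pi|^2_{\alpha_g}\leq m^2|\Pi|^2_{\alpha_h}\leq Cm^2u_h$. Thus the locally Lipschitz function $m$ satisfies $(\log m)'\leq Cm$ almost everywhere. So $m$ is bounded, and the metrics $g(t)$ are uniformly equivalent to $h$.

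Let $G=(g^{k\b l})$ and let $\nabla$ be the Chern connection of $h$. We claim that $|\nabla G|_h$ is bounded. Otherwise there are $x_\nu\to x_\infty$ and $t_\nu\to T$ with
$$K_\nu:=|\nabla G|_h(x_\nu,t_\nu)=\max_{M\times[0,t_\nu]}|\nabla G|_h\to\infty.$$
In a chart around $x_\infty$ put $G_\nu(z,s)=G(x_\nu+z/K_\nu,\,t_\nu+s/K_\nu^2)$. On each compact subset of $\mb C^n\times(-\infty,0]$, these matrices are defined for large $\nu$. They are bounded and positive definite, with constants independent of $\nu$ and of the subset. Their spatial gradients are uniformly bounded, and are bounded away from zero at $(0,0)$.

By \eqref{flow2}, every entry of $G_\nu$ solves a scalar equation for the uniformly parabolic operator $\p_s-G_\nu^{i\b j}\p_i\p_{\b j}$ with bounded right side. The Krylov-Safonov estimate bounds $G_\nu$ locally in a H\"older norm. The interior $W^{2,1}_p$ estimates and the Sobolev embedding then do the same for its spatial gradient (see \cite[Chapter VII]{Lieb}). So a subsequence of $G_\nu(\cdot,0)$ converges in $C^1_{\rm loc}(\mb C^n)$ to a bounded, nonconstant $G_\infty$. For constant $\xi$, admissibility gives
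$$\ddb\big(G_\nu^{k\b l}\xi_k\b\xi_l\big)\geq-K_\nu^{-2}\,\xi\otimes\b\xi .$$
Hence $G_\infty^{k\b l}\xi_k\b\xi_l$ is a bounded plurisubharmonic function on $\mb C^n$, and so is constant. As $\xi$ is arbitrary, $G_\infty$ is constant. This contradiction proves the claim.

The same interior estimates, followed by the Schauder estimates, now bound all derivatives of $G$ up to time $T$. The flow therefore extends past $T$, contrary to maximality.
\end{proof}

We will use the standard compactness of quasi-plurisubharmonic functions: for fixed $C_0$, the set
\begin{equation}\label{cpt}
\{\phi\in C^\infty(M):\ \ddb\phi\geq-C_0h,\ \max\phi=0\}
\end{equation}
is relatively compact, and in particular bounded, in $L^1(M,dV_h)$.

The following theorem is the key step in the proof of Theorem \ref{main}. The use of a quasi-plurisubharmonic weight in the maximum principle is in the spirit of Tsuji \cite{Tsu}. Here the weight is built from the solution itself.

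\begin{thm}\label{shrink}
There is $\epsilon>0$ such that $g(t)\leq w^{-\epsilon}h$ on $M\times[0,T)$. Moreover, $w^{-\epsilon}\to0$ in $L^1(M)$ as $t\to T$.
\end{thm}

\begin{proof}
The identity is a holomorphic section of $(T^*M,g^{-1})\otimes(TM,h)$ with squared norm $\tau$. By \eqref{adm}, the curvature of the first factor in a direction $X$ has eigenvalues at most $|X|_g^2\leq|X|_h^2$. The second factor is fixed. Hence there is a constant $C_1>0$, independent of $t$, with $\ddb\log\tau\geq-C_1h$. This inequality passes to sums and integrals of positive functions, so
\begin{equation}\label{qpsh}
\ddb\log\tau\geq-C_1h,\qquad \ddb\log w\geq-C_1h .
\end{equation}

Put $\epsilon=\delta/(C_1+n)$ and consider
$$\Phi=\log(u_g/u_h)-\epsilon\log w$$
on the compact manifold of lines in $T^*M$. It vanishes at $t=0$. At a spatial minimum point we may take $\xi=e^n$. Since $n\geq2$, we have $\xi(e_1)=0$. By \eqref{speed}, \eqref{comp}, \eqref{delta} and \eqref{qpsh}, at this point
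$$\p_t\log u_g\geq\Theta_g(e_1,\xi)\geq\Theta_h(e_1,\xi)+\epsilon\,\ddb\log w(e_1,\b e_1)\geq(\delta-\epsilon C_1)\mu_1=\epsilon n\mu_1 .$$
On the other hand, $\p_t\log w=\tau/w\leq n\mu_1$. Thus $\p_t\Phi\geq0$ at every spatial minimum point, and so $\Phi\geq0$. This says that $g\leq w^{-\epsilon}h$.

By \eqref{qpsh}, the $L^1$ bound for the set \eqref{cpt} and Jensen's inequality, there is $c>0$ with $\int_M\tau\,dV_h\geq c\max_M\tau\geq c\,m(t)$. Lemma \ref{blow} gives $\int_Mw\,dV_h\to\infty$, hence $\max_Mw\to\infty$ as $t\to T$. By \eqref{qpsh} again, $\max_M\log w-\log w$ is bounded in $L^1$. So $w\to\infty$ in measure. Since $w^{-\epsilon}\leq1$, the second assertion follows.
\end{proof}

\section{The Proof of Theorem 0.1}

In this section we first prove two propositions which together give $c_1(M)>0$, and then examine rational curves. Until the final proof, $h$ is an admissible metric, $\delta$ is as in \eqref{delta}, and $\Delta=\Delta_h$.

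The first proposition uses the heat flow on $(1,1)$-forms. In the K\"ahler case, the preservation of positivity by this flow is familiar from Ni-Tam \cite{NT} and, for orthogonal bisectional curvature, from Ni-Niu \cite{NN}.

\begin{prop}\label{heat}
Let $\eta_0$ be a smooth closed real $(1,1)$-form. Suppose that there are smooth functions $\phi_\nu$ and $b_\nu$ with
$$\eta_0+\ddb\phi_\nu\geq-b_\nu h,\qquad 0<b_\nu\leq1,\qquad b_\nu\to0\ \text{in }L^1(M).$$
Then there is $\phi\in C^\infty(M)$ such that $\eta_0+\ddb\phi$ is either positive definite or identically zero.
\end{prop}

\begin{proof}
We begin with a pointwise inequality. Let $\eta$ be a closed real $(1,1)$-form and $b$ a smooth function. Suppose that $\beta=\eta+bh\geq0$ on $M$, and that $\beta(X,\b X)=0$ for an $h$-unit vector $X\in T_xM$. We claim that at $x$
\begin{equation}\label{null}
\ddb(\tr_h\eta)(X,\b X)\geq\delta\tr_h\beta-\Delta b-C(|b|+|\p b|_h),
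\end{equation}
where $C$ depends only on $h$.

By a translation and a linear change in a chart from a fixed finite atlas, arrange that $x=0$, $h_{i\b j}(0)=\delta_{ij}$, $X=\p_1$, and $\beta(0)$ is diagonal. Put $S^i_j=\p_1h^{i\b j}(0)$. Since $\eta$ is closed, at $x$ we have
$$\p_1\p_{\b1}\tr_h\eta=\sum_j\p_j\p_{\b j}\eta_{1\b1}+2\,\mathrm{Re}\sum_{i,j}S_j^i\,\p_{\b j}\eta_{i\b1}+\p_1\p_{\b1}h^{i\b j}\,\eta_{i\b j}.$$
Substituting $\eta=\beta-bh$ gives the same expression in $\beta$, plus $-\Delta b+O(|b|+|\p b|_h)$. For $\tilde X=\p_1+S^i_jz^j\p_i$, the function $\beta(\tilde X,\o{\tilde X})$ has a minimum at $x$. Its Laplacian there is nonnegative:
$$\sum_j\p_j\p_{\b j}\beta_{1\b1}+2\,\mathrm{Re}\sum_{i,j}S^i_j\,\p_{\b j}\beta_{i\b1}+\sum_{i,j}|S_j^i|^2\beta_{i\b i}\geq0 .$$
Therefore
$$\p_1\p_{\b1}\tr_h\eta\geq\sum_i\Big(\p_1\p_{\b1}h^{i\b i}-\sum_j|S^i_j|^2\Big)\beta_{i\b i}-\Delta b-C(|b|+|\p b|_h).$$
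The bracket equals $\Theta_h(\p_1,dz^i)$, as one sees by minimizing \eqref{hess} over the lifts of $\p_1$. It is at least $\delta$ for $i\neq1$, and $\beta_{1\b1}=0$. This proves \eqref{null}.

By the compactness of \eqref{cpt}, after adding constants and passing to a subsequence we may assume that $\phi_\nu$ converges in $L^1$. For $t\geq0$ solve the linear equations
$$\p_t\varphi_\nu=\Delta\varphi_\nu+\tr_h\eta_0,\quad\varphi_\nu(0)=\phi_\nu,\qquad\qquad\p_tv_\nu=\Delta v_\nu,\quad v_\nu(0)=4b_\nu^2 .$$
The form $\eta_\nu=\eta_0+\ddb\varphi_\nu$ satisfies $\p_t\eta_\nu=\ddb\tr_h\eta_\nu$. With $A=C^2+C+1$, the positive function $b=e^{At}\sqrt{v_\nu}$ satisfies
$$(\p_t-\Delta)b=Ab+|\p b|_h^2/b>C(b+|\p b|_h).$$
The form $\beta=\eta_\nu+bh$ is positive definite at $t=0$. At a first unit null vector $X$ we would have $\p_t\beta(X,\b X)\leq0$, whereas \eqref{null} gives $\p_t\beta(X,\b X)>0$. Hence
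$$\eta_\nu\geq-e^{At}\sqrt{v_\nu}\,h\qquad\text{for all }t\geq0.$$

The heat kernel of $\Delta$ is smooth for $t>0$. So on compact subsets of $M\times(0,\infty)$, $v_\nu\to0$ uniformly and $\varphi_\nu$ converges smoothly to some $\varphi$. The limit $\eta=\eta_0+\ddb\varphi$ is nonnegative and satisfies $\p_t\eta=\ddb\tr_h\eta$ for $t>0$.

Suppose that $\eta(1)$ has a unit null vector $X\in T_xM$. The function $t\mapsto\eta(X,\b X)$ has a minimum at $t=1$, so its derivative vanishes there. Then \eqref{null} with $b=0$ gives $\tr_h\eta(x,1)=0$. But $\tr_h\eta$ is a nonnegative solution of the heat equation. By the strong maximum principle it vanishes on $M\times(0,1]$, so $\eta(1)=0$. Thus $\phi=\varphi(1)$ has the required property.
\end{proof}

\begin{prop}\label{fano}
The anticanonical bundle of $M$ has a Hermitian metric of positive curvature.
\end{prop}

\begin{proof}
We use the notation of Section 2. By \eqref{ric} and Theorem \ref{shrink},
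$$\Ric(h)+\ddb\log\frac{\det h}{\det g(t)}=\Ric(g(t))\geq-w^{-\epsilon}h,$$
and $w^{-\epsilon}\to0$ in $L^1$ as $t\to T$. So Proposition \ref{heat} applies to $\eta_0=\Ric(h)$. If $\Ric(h)+\ddb\phi>0$, then $e^{-\phi}\det h$ is the required metric. It remains to exclude the case $\Ric(h)=\ddb f$ with $f\in C^\infty(M)$.

In that case fix $t<T$ and put $F=f+\log(\mu_1\cdots\mu_n)$. This is a smooth function with $\ddb F=\Ric(g)$. Let $\log(u_g/u_h)-F$ attain its minimum at a covector $\xi$ over $x$. We may take $\xi=e^n$, and $x$ is then a maximum point of $f+\log(\mu_1\cdots\mu_{n-1})$. By \eqref{comp} and \eqref{delta},
$$\Theta_g(e_1,e^n)\geq\delta\mu_1+\Ric(g)(e_1,\b e_1).$$
On the other hand, \eqref{adm} gives $\Theta_g(e_1,e^1)>-1$ and $\Theta_g(e_1,e^a)>0$ for $a\neq1$. Hence
$$\Ric(g)(e_1,\b e_1)=\sum_a\Theta_g(e_1,e^a)\geq\Theta_g(e_1,e^n)-1 .$$
It follows that $\delta\mu_1(x)\leq1$. Consequently, at every point of $M$,
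$$\mu_1\leq\mu_1\cdots\mu_{n-1}\leq\delta^{1-n}e^{\max f-\min f}.$$
This bound does not depend on $t$. However, Theorem \ref{shrink} shows that $\mu_1\geq w^\epsilon$, which is unbounded as $t\to T$. This contradiction completes the proof.
\end{proof}

The following lemma is the Hermitian form of \cite[Lemma 2.2]{FLW}, and rests on the same observation.

\begin{lemma}\label{curve}
For every nonconstant holomorphic map $f:\mb P^1\to M$, the bundle $f^*TM$ is a direct sum of line bundles of positive degree.
\end{lemma}

\begin{proof}
By Grothendieck's theorem, $f^*TM$ is a direct sum of line bundles. If one of them has degree $\leq0$, then $f^*T^*M$ has a nonzero holomorphic section. We regard it as a map $s:\mb P^1\to T^*M$ lifting $f$. The holomorphic $1$-form $s^*\lambda$ on $\mb P^1$ vanishes, so $s$ annihilates the image of $df$. By \eqref{hess} and \eqref{delta}, $u_h\circ s$ is subharmonic on $\mb P^1$, and strictly so wherever $s\neq0$ and $df\neq0$. This is impossible on a compact Riemann surface.
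\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{quasi}, $M$ carries a Hermitian metric whose orthogonal bisectional curvature is positive everywhere. A large constant multiple of this metric is admissible, so the results of this section apply to it. By Proposition \ref{fano} and the Kodaira embedding theorem, $M$ is a Fano manifold.

Mori's theorem (\cite{Mori}; for this formulation see \cite[Theorem V.3.2]{Kol}) states that an $n$-dimensional Fano manifold is biholomorphic to $\mb P^n$ if the pullback of its tangent bundle by every nonconstant holomorphic map from $\mb P^1$ is a direct sum of line bundles of positive degree. By Lemma \ref{curve}, $M$ has this property. Hence $M$ is biholomorphic to $\mb P^n$.
\end{proof}

\end{document}
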